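\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sieg}{\mathfrak{H}_g}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle_r}

\newtheoremstyle{st}{12pt}{12pt}{\itshape}{}{}{:}{ }{\textbf{(#2)}\ \textsc{#1}}
\theoremstyle{st}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
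\newtheorem{Defn}[equation]{Definition}
\numberwithin{equation}{section}
\newenvironment{Pf}[1][Proof]{\par\noindent\textsc{#1:} }{\quad$\blacksquare$\par\medskip}
\title{Special divisors over Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Hubbard proved that one cannot choose a point on every marked
Riemann surface of genus $g\geq 3$ holomorphically in the moduli. We show that
one cannot choose $n$ unordered points, even meromorphically, for any
$1\leq n\leq g-2$, and that for $n=g-1$ the only choices are the odd theta
characteristics. This follows from a rigidity theorem for the universal
Jacobian: a holomorphic section over Teichm\"uller space is either torsion or
Zariski dense. No equivariance or growth condition is assumed. As a further
consequence, the only zeros of Riemann's theta function which depend
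holomorphically on the period matrix throughout Siegel space are the odd
half-periods.
\end{abstract}

\section{Introduction}

A recurring problem in the theory of Riemann surfaces is to make some choice,
of a point, a differential or a map to the sphere, on all surfaces of a given
genus $g\geq 2$ at once and holomorphically in the moduli. The most favourable
place to attempt this is Teichm\"uller space $\T$, which is contractible and
Stein, so that neither monodromy nor cohomology stands in the way. Even so,
Hubbard \cite{Hub} showed that the universal curve $\pi:\V\to\T$ has no
holomorphic section when $g\geq 3$. On the other hand, the zeros of a
normalised abelian differential give a holomorphic choice of $2g-2$ unordered
points \cite{Bers}. It is natural to ask how few points will do.

By a \emph{meromorphic section} of the relative symmetric product
$\Sym^n\V\to\T$ we shall mean an effective divisor $Z\subset\V$, all of whose
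components dominate $\T$, which has degree $n\geq1$ on the general fibre
$C_t=\pi^{-1}(t)$. It is a \emph{holomorphic section} if $Z$ contains no fibre.
Such sections were studied by Earle and Kra, and the known picture is as
follows:

\begin{itemize}
\item for $n=1$ there are no holomorphic sections, apart from the six
Weierstrass points when $g=2$ (see \cite{Hub}, and \cite{EK76} for punctured
surfaces);
\item for $n=g-1$ there are meromorphic sections given by half-canonical
divisors \cite{EK86};
\item for $n\geq 2g-2$ there are holomorphic sections \cite{Bers,EK87}.
\end{itemize}

We know of no result in the literature which excludes any degree $n\geq 2$, or
which decides whether the half-canonical sections are the only ones of their
degree. Our first theorem determines exactly which degrees occur for meromorphic
sections, and classifies those of least degree.

\begin{Thm}\label{divisors}
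Let $g\geq 2$.
\begin{itemize}
\item If $1\leq n\leq g-2$ then $\Sym^n\V\to\T$ has no meromorphic section.
\item If $n=g-1$ it has exactly $2^{g-1}(2^g-1)$ meromorphic sections, one for
each odd theta characteristic. These are holomorphic if $g\leq 4$, and none of
them is holomorphic if $g\geq5$.
\item If $n\geq g$ it has meromorphic sections.
\end{itemize}
\end{Thm}

We study a section through its image under the Abel--Jacobi map. In algebraic
geometry this would settle matters at once, since by the strong Franchetta
theorem \cite{Mes} the only rational sections of the Picard varieties over
moduli space are the powers of the canonical bundle. Over $\T$ there is no such
statement: if $J\to\T$ is the family of Jacobians, \emph{every} holomorphic map
$\T\to\C^g$ defines a section of $J$. Our main result says that, torsion
sections aside, none of these satisfies an algebraic equation. Let $M$ be the
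quotient of $\T$ by the level $8$ mapping class group and let $\J\to M$ be the
corresponding algebraic family of Jacobians. Call a section of $J$
\emph{Zariski dense} if its image in $\J$ is so. (The choice of level is
immaterial.)

\begin{Thm}\label{main}
Every holomorphic section of $J\to\T$ is either torsion or Zariski dense.
\end{Thm}

Together with Serre duality on the fibres, this determines the Brill--Noether
theory of the universal Teichm\"uller curve. Recall that a line bundle on a
curve is \emph{special} if both $h^0$ and $h^1$ are non-zero.

\begin{Thm}\label{special}
Let $t\mapsto L_t$ be a holomorphic section of $\Pic^d(\V/\T)$ such that every
$L_t$ is special. Then $L$ is the trivial bundle, the canonical bundle or an odd
theta characteristic.
\end{Thm}

The proof of (\ref{main}) has three stages. We first show, by Nevanlinna
theory, that a section which is not Zariski dense has logarithmically growing
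height along any disc centred in a suitable open subset of $\T$. Next we take
the disc to be the Teichm\"uller disc of an abelian differential $\omega$. Here
slow growth forces the real periods of the section against $\omega$ to be
constant. Finally we let $\omega$ vary, deduce that all the real co-ordinates
of the section are constant, and use monodromy to see that they are rational.

Each stage has its antecedents. The first is a version of the Bloch--Ochiai
theorem \cite{Och} for a moving abelian variety. Its algebraic core adapts the
method of derivations of Ax \cite{Ax} (compare Buium \cite{Bui}), and it ends
with Tate's duplication argument for canonical heights. The closest results we
know are those of Corvaja, Noguchi and Zannier \cite{CNZ} on transcendental
sections of abelian schemes over affine curves, and those of Yamanoi \cite{Yam}
on discs in a fixed semi-abelian variety. The second stage is a transcendental
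counterpart of M\"oller's finiteness theorem for Mordell--Weil groups over
Teichm\"uller curves \cite{Mol}; flat geometry was applied to section problems
over strata by Apisa \cite{Api}. The third exploits the singularities of an
integral at the zeros of a differential. In this it resembles Royden's analysis
of the Teichm\"uller norm \cite{Roy}, on which \cite{Hub} and \cite{EK76} rest,
although we make no use of the Teichm\"uller or Kobayashi metrics.

Here are some further consequences. Write $\Sieg$ for the Siegel upper
half-space and $\theta(z,\tau)$ for Riemann's theta function.

\begin{Cor}\label{applications}
Let $g\geq2$.
\begin{itemize}
\item If $g\geq 3$, the least degree on the general fibre of a meromorphic
function on $\V$, non-constant on that fibre, is $g+1$.
\item Every holomorphic section of the universal abelian variety over $\Sieg$
is either torsion or Zariski dense.
\item If $e$ is a holomorphic map from $\T$ or from $\Sieg$ to $\C^g$, and
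$\theta(e,\tau)$ vanishes identically, then $e$ is an odd half-period.
\end{itemize}
\end{Cor}

One question remains. We do not decide whether there are \emph{holomorphic}
sections in the degrees $g\leq n\leq 2g-3$. In that range the Abel--Jacobi map
is surjective, so a section is not confined to a proper subvariety of the
Jacobian.

\textbf{Outline of the paper:}

\begin{enumerate}
\item Section 2 proves a Liouville theorem for the universal elliptic curve, to
which everything will be reduced.
\item Section 3 introduces the height of a section and collects what we need
about theta functions.
\item Section 4 bounds the height of a section lying in a subvariety.
\item Section 5 applies the bound along Teichm\"uller discs and proves
(\ref{main}).
\item Section 6 deduces (\ref{special}), (\ref{divisors}) and
(\ref{applications}).
\end{enumerate}


\section{Digression on elliptic curves}

The source of the rigidity is already visible in genus one. Throughout the paper
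we identify the unit disc $\DD$ with the upper half-plane $\HH$ by
\[
s=i\,\frac{1+w}{1-w},\qquad\text{so that}\qquad
\Imag s=\frac{1-|w|^2}{|1-w|^2},
\]
and we write $\mean{f}$ for the mean of a function $f$ over the circle $|w|=r$.
A holomorphic function $u$ on $\HH$ defines a section of the family of elliptic
curves $\C/(\Z+s\Z)$. Writing $u=x+sy$ with $x,y$ real, we may ask when the
co-ordinates $x$ and $y$ are constant. A weak growth condition is enough.

\begin{Prop}\label{liouville}
Let $u$ be holomorphic on $\HH$ and put $Q_1=(\Imag u)^2/\Imag s$. Suppose that
$(1-r)\mean{Q_1}\to0$ along some sequence $r\to1$. Then $u=x+sy$ for real
constants $x$ and $y$.
\end{Prop}

\begin{Pf}
Expand the harmonic function $\Imag u$ as
$\sum_{n\in\Z}u_nr^{|n|}e^{in\phi}$, where $w=re^{i\phi}$. Since
\[
\mean{|(1-w)\Imag u|^2}=(1-r^2)\mean{Q_1},
\]
every Fourier coefficient of $(1-w)\Imag u$ tends to zero along the given
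sequence. The $n$-th coefficient is $u_nr^{|n|}-u_{n-1}r^{|n-1|+1}$, so
$u_n=u_{n-1}$ for all $n$. Hence $\Imag u$ is $u_0$ times the Poisson kernel
$\Imag s$. The holomorphic function $u-u_0s$ is then real, and so constant.
\end{Pf}


\section{Sections and theta functions}

In this section we set up the analogue of $Q_1$ in higher genus, and translate
the failure of Zariski density into an equation between theta functions.

\subsection{Betti co-ordinates and the height}

For $\tau\in\Sieg$ put $Y=\Imag\tau$ and $A_\tau=\C^g/(\Z^g+\tau\Z^g)$. Every
$z\in\C^g$ is uniquely of the form $a+\tau b$ with $a,b\in\R^g$; these are its
\emph{Betti co-ordinates}. We set
\[
Q(z,\tau)=(\Imag z)^TY^{-1}(\Imag z)=b^TYb.
\]
A symplectic basis for the homology of the marking surface gives normalised
differentials $\omega_1,\dots,\omega_g$ on each $C_t$, and a period map
$\tau:\T\to\Sieg$ with $J_t=A_{\tau(t)}$. As $\T$ is simply connected, any
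holomorphic section of $J$ lifts to a holomorphic map $e:\T\to\C^g$.

Given holomorphic maps $\tau$ and $e$ on any complex manifold, write
$e=a+\tau b$ and define the $\C^g$-valued $(1,0)$-form
\[
\nabla e=de-(d\tau)\,b=da+\tau\,db.
\]
It vanishes identically precisely when $a$ and $b$ are locally constant. On a
plane domain we regard $\nabla e$ as the function $e'-\tau'b$.

\begin{Lem}\label{laplace}
On a plane domain, the Laplacian of $Q(e,\tau)$ is
$2\,\overline{\nabla e}^{\,T}Y^{-1}\nabla e$.
\end{Lem}

\begin{Pf}
Let $b_0$ be the value of $b$ at a point $w_0$, and put $f=e-\tau b_0$. Then
$Q(e,\tau)-Q(f,\tau)=2b_0^T\Imag e-b_0^TYb_0$ is harmonic. Since $\Imag f$
vanishes at $w_0$, the Laplacian of $Q(f,\tau)$ there is
$2\,\overline{f'}^{\,T}Y^{-1}f'$, and $f'(w_0)=\nabla e(w_0)$.
\end{Pf}

\begin{Defn}
The \emph{height} of a pair of holomorphic maps $\tau:\DD\to\Sieg$ and
$e:\DD\to\C^g$ is the function $H(r)=\mean{Q(e,\tau)}$.
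\end{Defn}

\subsection{Equations for subvarieties}

For $\sigma\in\frac14\Z^g/\Z^g$ let
\[
\Theta_\sigma(z,\tau)=\sum_{n\in\Z^g+\sigma}
\exp\big(4\pi i\,n^T\tau n+8\pi i\,n^Tz\big).
\]
Write $\Theta$ for the vector of these $N+1=4^g$ functions, $\|\Theta\|$ for the
largest of their moduli, and $\partial_j=\partial/\partial z_j$. A \emph{theta
function of order $\ell$} is an entire, $\Z^g$-periodic function of $z$ which is
multiplied by $\exp(-\pi i\ell\,m^T\tau m-2\pi i\ell\,m^Tz)$ under
$z\mapsto z+\tau m$, for $m\in\Z^g$. Let $\Gamma\subset Sp(2g,\Z)$ be the
principal congruence subgroup of level $8$. We use the following standard facts
\cite{BL,Igu}.

\begin{enumerate}
\item[(T1)] The $\Theta_\sigma(\cdot,\tau)$ have order $4$ and no common zero,
and they embed $A_\tau$ in $\PP^N$. Every theta function of order $4k$ is a form
of degree $k$ in them.
\item[(T2)] If $\tau$ depends holomorphically on $w$, then
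$\partial_w\Theta_\sigma=\kappa\sum_{j,k}\tau'_{jk}\,
\partial_j\partial_k\Theta_\sigma$, where $\kappa=1/(16\pi i)$.
\item[(T3)] For fixed $\tau$, the function $\log\|\Theta\|-4\pi Q$ is continuous
and lattice-periodic in $z$, hence bounded.
\item[(T4)] The map $(z,\tau)\mapsto([\Theta(0,\tau)],[\Theta(z,\tau)])$
descends to an algebraic morphism, with finite fibres, from the universal
abelian variety over $\Sieg/\Gamma$ to $\PP^N\times\PP^N$.
\end{enumerate}

By a \emph{theta polynomial} we mean a function
$p(z,\tau)=P(\Theta(0,\tau),\Theta(z,\tau))$, where $P$ is a bihomogeneous
polynomial with complex coefficients. Its zero set is invariant under the
lattice and under $\Gamma$.

\begin{Lem}\label{equation}
If the section of $J$ defined by $e:\T\to\C^g$ is not Zariski dense, there is a
theta polynomial $p$ such that $p(e(t),\tau(t))=0$ for all $t$, while
$p(z,\tau(t))$ does not vanish identically on $\C^g\times\T$.
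\end{Lem}

\begin{Pf}
By (T4) and Torelli's theorem, the irreducible variety $\J$ maps to
$\PP^N\times\PP^N$ with finite fibres. The closure of the image of a proper
subvariety therefore has smaller dimension than the closure of the image of
$\J$. Choose $P$ vanishing on the first but not on the second.
\end{Pf}

Say that $\tau$ is \emph{line-free} for $p$ if the zero set of $p(\cdot,\tau)$
in $\C^g$ contains no affine complex line.

\begin{Lem}\label{lines}
The line-free points form an open subset of $\Sieg$. It contains every $\tau$
for which $A_\tau$ is simple and $p(\cdot,\tau)\not\equiv0$.
\end{Lem}

\begin{Pf}
Suppose $\tau_k\to\tau$ and that $p(\cdot,\tau_k)$ vanishes on $z_k+\C v_k$. We
may take $|v_k|=1$ and, translating by the lattice, $z_k$ bounded. A subsequence
then converges to a line on which $p(\cdot,\tau)$ vanishes. This proves
openness. For the second claim, the Zariski closure in $A_\tau$ of the image of
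a line is a translate of a non-zero abelian subvariety, which is all of $A_\tau$
if $A_\tau$ is simple.
\end{Pf}


\section{Bounding the height}

This section is devoted to the following estimate, in which Jacobians play no
part.

\begin{Thm}\label{height}
Let $\tau:\DD\to\Sieg$ and $e:\DD\to\C^g$ be holomorphic, and let $p$ be a theta
polynomial with $p(e(w),\tau(w))\equiv0$. If $\tau(0)$ is line-free for $p$,
then $H(r)=O\big(\log\frac1{1-r}\big)$ along some sequence $r\to1$.
\end{Thm}

We fix $\tau$, $e$ and $p$ for the rest of the section. As in Bloch's argument,
the idea is that $e$ and its derivatives have Nevanlinna characteristic of the
order of $\log H$, and that the equation $p=0$ makes the projective co-ordinates
of the section algebraic over such functions. Those co-ordinates in turn control
$H$.

\subsection{Small functions}

Let $T(r,h)=m(r,h)+N(r,h)$ be the Nevanlinna characteristic of a meromorphic
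function $h$ on $\DD$, and put
\[
S(r)=1+\log^+H(r)+\log\frac1{1-r}.
\]
Call $E\subset[0,1)$ \emph{negligible} if $\int_Edr/(1-r)<\infty$. Let $\F$ be
the field of meromorphic functions $h$ on $\DD$ such that $T(r,h)=O(S(r))$ as
$r\to1$ outside some negligible set.

\begin{Lem}\label{small}
The field $\F$ is closed under differentiation, and it contains every
meromorphic function on $\DD$ which is algebraic over it. It contains the
entries of $\tau$ and of $e$, and all the Taylor coefficients at $z=0$ of the
functions $\Theta_\sigma(z,\tau(w))$.
\end{Lem}

\begin{Pf}
The lemma on the logarithmic derivative in the disc \cite[Ch.~2]{Hay} states
that, for non-constant $h$,
\[
m(r,h'/h)=O\Big(\log^+T(r,h)+\log\frac1{1-r}\Big)
\]
outside a negligible set. Since $T(r,h')\leq2T(r,h)+m(r,h'/h)+O(1)$, the first
claim follows. If $h^n+h_1h^{n-1}+\dots+h_n=0$ then
$T(r,h)\leq\sum_i T(r,h_i)+O(1)$, which gives the second.

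For non-zero $\xi\in\R^g$ the function $\xi^T\tau\xi$ maps $\DD$ to $\HH$. By
the inequalities of Schwarz and Harnack there is a constant $C$ such that
\[
|\tau_{jk}|\leq\frac{C}{1-r},\qquad \xi^TY\xi\geq\frac{1-r}{C}\,|\xi|^2
\qquad\text{on } |w|=r.
\]
So $\tau_{jk}\in\F$. Estimating the theta series term by term, each derivative
$\partial^\alpha\Theta_\sigma(0,\tau(w))$ is bounded by a constant times a power
of $(1-r)^{-1}$, and so also lies in $\F$. Finally
$(\Imag e_j)^2\leq Y_{jj}\,Q(e,\tau)$ by Cauchy--Schwarz, whence
\[
\mean{|e_j|^2}\leq2\mean{(\Imag e_j)^2}+|e_j(0)|^2
\leq\frac{2C\,H(r)}{1-r}+|e_j(0)|^2 .
\]
Concavity of the logarithm now gives $T(r,e_j)=O(S(r))$.
\end{Pf}

From now on we regard the $\Theta_\sigma$ as functions of
$(w,z)\in\DD\times\C^g$. The next lemma says that our family of abelian
varieties is defined over $\F$.

\begin{Lem}\label{descent}
\begin{enumerate}
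\item Let $G$ be holomorphic on $\DD\times\C^g$, with all its Taylor
coefficients at $z=0$ in $\F$. Suppose $G(w,\cdot)$ is a theta function of order
$4k$ for every $w$. Then $G$ is a form of degree $k$ in the $\Theta_\sigma$ with
coefficients in $\F$.
\item For $w$ outside a countable set, the homogeneous ideal of
$A_{\tau(w)}\subset\PP^N$ is spanned by the values at $w$ of forms over $\F$
which vanish identically on $\Theta$.
\end{enumerate}
\end{Lem}

\begin{Pf}
Replace $G$, and each monomial of degree $k$ in the $\Theta_\sigma$, by its
sequence of Taylor coefficients. We obtain finitely many sequences with entries
in $\F$. By considering minors, the rank over $\F$ of any collection of these
equals the rank over $\C$ of their values at $w$, for all but countably many
$w$. By (T1), adjoining $G$ to the monomials does not raise the rank at any $w$,
which proves the first part. Equality of ranks for the monomials alone shows
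that their linear relations over $\F$ specialise to span their linear relations
at $w$. Letting $k$ vary gives the second part.
\end{Pf}

\subsection{Derivations}

Choose one of the $\Theta_\sigma$, call it $\Theta_*$, which does not vanish
identically on the graph $z=e(w)$. Put
\[
x_\sigma=\Theta_\sigma/\Theta_*,\qquad \zeta_j=\partial_j\Theta_*/\Theta_*,
\]
and let $\RR$ be the ring of meromorphic functions on $\DD\times\C^g$ generated
by $\F$ and the $x_\sigma$. The functions $\Theta_*^2\,\partial_kx_\sigma$ and
$\Theta_*^2\,\partial_k\zeta_j$ are holomorphic, and are theta functions of
order $8$ in $z$. By (\ref{descent}), therefore,
\begin{equation}\label{closed}
\partial_k\RR\subset\RR,\qquad \partial_k\zeta_j\in\RR .
\end{equation}
For $F\in\RR[\zeta_1,\dots,\zeta_g]$ write $\widehat F(w)=F(w,e(w))$, a
meromorphic function on $\DD$.

\begin{Prop}\label{algebraic}
Each $\widehat x_\sigma$ belongs to $\F$.
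\end{Prop}

\begin{Pf}
Let $\G$ be the field generated over $\F$ by the $\widehat x_\sigma$ and the
$\widehat\zeta_j$. The operator $\delta=\partial_w+\sum_k e_k'\partial_k$
commutes with each $\partial_j$ and satisfies
$(\widehat F)'=\widehat{\delta F}$. Let $y$ be any one of the functions
$x_\sigma$ or $\zeta_m$. The heat equation (T2) gives
\[
\partial_wy=\kappa\sum_{j,k}\tau'_{jk}
\big(\partial_j\partial_ky+2\zeta_j\,\partial_ky\big).
\]
Hence, by (\ref{small}) and (\ref{closed}),
\begin{equation}\label{delta}
\delta y=G_y+2\kappa\sum_{j,k}\tau'_{jk}\,\zeta_j\,\partial_ky
\qquad\text{with } G_y\in\RR \text{ and } \partial_ky\in\RR.
\end{equation}
In particular $\G$ is closed under differentiation.

\emph{Co-ordinates for derivations.} Let $D$ be a derivation of $\G$ which
vanishes on $\F$. We claim there is a unique $v\in\G^g$ such that
\begin{equation}\label{tangent}
D\widehat F=\sum_kv_k\,\widehat{\partial_kF}\qquad\text{for all }F\in\RR.
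\end{equation}
Consider the Jacobian matrix, evaluated at $(\widehat x_\sigma)$, of the
polynomial relations over $\F$ among the $x_\sigma$. Its kernel contains the
vector $(D\widehat x_\sigma)$ and the $g$ vectors
$(\widehat{\partial_kx_\sigma})$. Specialise to a general $w$. By
(\ref{descent}) and (T1), the kernel of the specialised matrix is the tangent
space to the smooth variety $A_{\tau(w)}$ at $e(w)$, and the $g$ vectors become
a basis of it. So over $\G$ the kernel has dimension at most $g$, and those
vectors are independent. This gives (\ref{tangent}) for $F=x_\sigma$, and the
general case follows by the Leibniz rule. Now define $u\in\G^g$ by
\[
D\widehat\zeta_m=\sum_kv_k\,\widehat{\partial_k\zeta_m}+u_m .
\]
The map $D\mapsto(v,u)$ is $\G$-linear and injective.

\emph{Differentiating a derivation.} Since $\F$ is closed under
differentiation, $D'h=(Dh)'-D(h')$ defines another derivation of $\G$ vanishing
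on $\F$. Put $u_y=0$ if $y=x_\sigma$, and $u_y=u_m$ if $y=\zeta_m$. Then
\begin{align*}
(D\widehat y\,)'&=\sum_kv_k'\,\widehat{\partial_ky}
+\sum_kv_k\,\widehat{\delta\partial_ky}+u_y',\\
D(\widehat y\,')&=\sum_kv_k\,\widehat{\partial_k\delta y}
+2\kappa\sum_{j,k}\tau'_{jk}\,u_j\,\widehat{\partial_ky},
\end{align*}
where the second line comes from (\ref{delta}) and (\ref{tangent}). Subtracting,
we see that $D'$ has co-ordinates $(v'-2\kappa\tau'u,\ u')$. Change co-ordinates
to
\[
\mu=2\kappa u,\qquad\lambda=v-\tau\mu .
\]
If $D$ corresponds to $(\lambda,\mu)$, then $D'$ corresponds to
$(\lambda',\mu')$. The pairs $(\lambda,\mu)$ therefore form a subspace of
$\G^{2g}$ which is closed under componentwise differentiation. Take its basis in
reduced echelon form. The derivative of a basis vector lies in the subspace and
has zeros in all the pivot positions, so it vanishes. Thus the derivations for
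which $\lambda$ and $\mu$ are \emph{constant} span all the derivations.

\emph{Using the equation.} Let $D$ be a derivation with $\lambda,\mu\in\C^g$.
Then $v=\lambda+\tau\mu$ is holomorphic with entries in $\F$. So
$\partial_v=\sum_k v_k\partial_k$ maps $\RR$ to itself, and
$\widehat{\partial_vF}=D\widehat F$. Let $F\in\RR$ be $p$ divided by the
appropriate power of $\Theta_*$. Since $\widehat F=0$, induction gives
$\widehat{\partial_v^{\,k}F}=0$ for all $k$. By Taylor's theorem,
$p(\cdot,\tau(w))$ vanishes on $e(w)+\C\,v(w)$ whenever $\Theta_*(w,e(w))\neq0$.
For $w$ near $0$ the point $\tau(w)$ is line-free, by (\ref{lines}), and we
conclude that $v\equiv0$.

It follows that every derivation of $\G$ over $\F$ kills the
$\widehat x_\sigma$. In characteristic zero this means that they are algebraic
over $\F$, and (\ref{small}) completes the proof.
\end{Pf}

\subsection{Proof of the bound}

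\begin{Pf}[Proof of (\ref{height})]
The functions $\Theta_\sigma(w,e(w))$ have no common zero. A zero of
$\Theta_*(w,e(w))$ is therefore a pole, of the same order, of some
$\widehat x_\sigma$. By Jensen's formula and (\ref{algebraic}),
\begin{equation}\label{naive}
\mean{\log\|\Theta(w,e(w))\|}\leq\sum_\sigma T(r,\widehat x_\sigma)+O(1)=O(S(r))
\end{equation}
outside a negligible set.

Next, $\Theta_\sigma(w,2z)$ is a theta function of order $16$, so by
(\ref{descent}) it is a quartic form in $\Theta(w,z)$ with coefficients in $\F$.
Let $\gamma(w)$ be $1$ plus the sum of the moduli of all these coefficients.
Then $\mean{\log\gamma}=O(S(r))$ outside a negligible set, and
$\|\Theta(w,2z)\|\leq\gamma(w)\|\Theta(w,z)\|^4$. Iterating this inequality and
using (T3), we find
\[
4\pi Q(z,\tau(w))=\lim_{k\to\infty}4^{-k}\log\|\Theta(w,2^kz)\|
\leq\log\|\Theta(w,z)\|+\tfrac13\log\gamma(w).
\]
Put $z=e(w)$ and take means. With (\ref{naive}) this gives
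\[
H(r)=O\Big(1+\log^+H(r)+\log\frac1{1-r}\Big)
\]
outside a negligible set. The term $\log^+H$ can be absorbed on the left, and
the complement of a negligible set accumulates at $1$.
\end{Pf}


\section{Rigidity along Teichm\"uller discs}

Logarithmic height does not force a section to have constant Betti co-ordinates
along an arbitrary disc; algebraic sections over compact curves have logarithmic
height on the universal cover. We now turn to discs which contain a copy of the
situation of Section 2.

\subsection{Flat discs}

\begin{Defn}
A \emph{flat disc} is a holomorphic map $\tau:\HH\to\Sieg$ together with a
vector $c(s)=c_0+sc_1$, not identically zero, such that
$\tau(s)c(s)=d_0+sd_1$. Here $c_0,c_1,d_0,d_1\in\R^g$ are constant.
\end{Defn}

The basic example comes from a non-zero holomorphic $1$-form $\omega$ on $C_t$.
For $s\in\HH$ there is a unique complex structure on the underlying surface for
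which $\omega_s=\Real\omega+s\Imag\omega$ is holomorphic. This defines the
\emph{Teichm\"uller disc} of $\omega$, a holomorphic map $\HH\to\T$ sending $i$
to $t$. Its tangent vector at $i$ is a non-zero multiple of the class of the
Beltrami differential $\overline\omega/\omega$. If $c(s)$ is the vector of
$A$-periods of $\omega_s$, then $\tau c$ is the vector of $B$-periods, and so we
have a flat disc.

\begin{Prop}\label{flat}
Let $(\tau,c)$ be a flat disc and $e:\HH\to\C^g$ a holomorphic map. Suppose
$p(e,\tau)\equiv0$ for a theta polynomial $p$ for which $\tau(i)$ is line-free.
Then $c^T\nabla e\equiv0$.
\end{Prop}

\begin{Pf}
Write $e=a+\tau b$ and consider the holomorphic function $u=c^Te$. Since $\tau$
is symmetric, $u=x+sy$ for the real functions $x=c_0^Ta+d_0^Tb$ and
$y=c_1^Ta+d_1^Tb$. Now $d_1=\tau c_1+\tau'c$, so $y=c_1^Te+c^T\tau'b$, and hence
\begin{equation}\label{project}
u'-y=c^T\nabla e .
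\end{equation}
We also have $\overline c^{\,T}Yc=\Imag(\overline c^{\,T}\tau c)=\alpha\Imag s$,
where $\alpha=c_0^Td_1-c_1^Td_0$ is a positive constant.

Let $Q_1=(\Imag u)^2/\Imag s$. Apply (\ref{laplace}) in genus one to $u$, and in
genus $g$ to $e$. By (\ref{project}) and Cauchy--Schwarz,
\[
\Delta Q_1=\frac{2\,|c^T\nabla e|^2}{\Imag s}\leq\alpha\,\Delta Q(e,\tau).
\]
So $\alpha Q(e,\tau)-Q_1$ is subharmonic, and $\mean{Q_1}\leq\alpha H(r)+O(1)$.
By (\ref{height}) this is $O(\log\frac1{1-r})$ along a sequence $r\to1$. Then
(\ref{liouville}) shows that $x$ and $y$ are constant, so $u'=y$.
\end{Pf}

\subsection{A lemma on quadratic differentials}

For each $\omega$, the last result controls one component of $\nabla e$ in one
direction. When $g>3$ these directions form a thin subset of the tangent space
to $\T$. They suffice because $\overline\omega/\omega$ depends on $\omega$ in a
very non-linear way.

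\begin{Lem}\label{linear}
Let $C$ be a curve of genus $2$, or a non-hyperelliptic curve of genus $g\geq3$.
Let $B:H^0(K_C)\to H^0(K_C^2)$ be a complex linear map such that
\[
\int_CB(\omega)\,\frac{\overline\omega}{\omega}=0
\qquad\text{for all }\omega\neq0 .
\]
Then $B=0$.
\end{Lem}

\begin{Pf}
Fix $\omega$ with simple zeros. Let $\eta\in H^0(K_C)$ have no zero in common
with $\omega$, and put $f=-\omega/\eta$. For $\lambda\in\C$ let
$m_\lambda=B(\omega+\lambda\eta)\,\overline\eta/\eta$. This is a bounded
$(1,1)$-form on $C$, complex affine in $\lambda$. Since
$\omega+\lambda\eta=(\lambda-f)\eta$, the hypothesis says that
\[
\Phi(\lambda)=\int_C\frac{\overline{\lambda-f}}{\lambda-f}\;m_\lambda
\]
vanishes identically. In the sense of distributions,
$\partial_{\bar\lambda}(\overline\lambda/\lambda)=1/\lambda$, and
$\partial_{\bar\lambda}(1/\lambda)$ is $\pi$ times the Dirac mass. So
$\partial_{\bar\lambda}\Phi=\int_Cm_\lambda/(\lambda-f)$, and
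$\partial^2_{\bar\lambda}\Phi$ is $\pi$ times the density at $\lambda$ of the
push-forward $f_*m_\lambda$. Now $0$ is a regular value of $f$, and $\eta$ does
not vanish on $f^{-1}(0)$. The push-forward therefore has a smooth density near
$0$, and both derivatives are continuous functions there. Evaluating them at
$\lambda=0$ gives
\begin{equation}\label{two}
\int_CB(\omega)\,\frac{\overline\eta}{\omega}=0,\qquad\qquad
\sum_{\omega(P)=0}\frac{B(\omega)(P)\;\overline{\eta(P)}^{\,2}}{|\omega'(P)|^2}=0 .
\end{equation}
In the second formula the differentials are written as functions in a local
co-ordinate at $P$, and we have used $f'(P)=-\omega'(P)/\eta(P)$. By continuity
both identities hold for every $\eta\in H^0(K_C)$.

By Max Noether's theorem \cite[Ch.~III]{ACGH}, or directly when $g=2$, the
squares $\eta^2$ span $H^0(K_C^2)$. In the second identity we may therefore
replace $\eta^2$ by $B(\omega)$. The sum becomes
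$\sum|B(\omega)(P)|^2/|\omega'(P)|^2$, so $B(\omega)$ vanishes at every zero of
$\omega$. Thus $\eta=B(\omega)/\omega$ is holomorphic, and for this $\eta$ the
first identity reads $\int_C|\eta|^2=0$. Hence $B(\omega)=0$. Forms with simple
zeros are dense, so $B=0$.
\end{Pf}

\subsection{Proof of the dichotomy}

It remains to see which sections with constant Betti co-ordinates can lie in a
subvariety. The group $\Gamma$ permutes these sections through its linear action
on $\R^{2g}$, which preserves the standard symplectic form $(\cdot,\cdot)$.

\begin{Lem}\label{monodromy}
Let $\Lambda\subset\R^{2g}$ be closed, and invariant under $\Gamma$ and under
translation by $\Z^{2g}$. If $\Lambda$ contains a vector
$\beta\notin\mathbb Q^{2g}$, then $\Lambda=\R^{2g}$.
\end{Lem}

\begin{Pf}
For $\gamma\in\Z^{2g}$ and $k\in\Z$, the transvection
$x\mapsto x+8k(x,\gamma)\gamma$ lies in $\Gamma$. So if $x\in\Lambda$ and
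$(x,\gamma)$ is irrational, then $x+\R\gamma\subset\Lambda$. The vectors
$\gamma\in\Z^{2g}$ with $(\beta,\gamma)$ rational lie in a proper subspace.
Hence we can choose linearly independent
$\gamma_1,\dots,\gamma_{2g}\in\Z^{2g}$ with every $(\beta,\gamma_j)$ irrational.

Suppose inductively that $\Lambda$ contains
$\Lambda_j=\beta+\R\gamma_1+\dots+\R\gamma_j$. The affine function
$(\cdot,\gamma_{j+1})$ on $\Lambda_j$ is irrational at $\beta$, so it is
irrational on a dense subset. Since $\Lambda$ is closed, it contains
$\Lambda_{j+1}$.
\end{Pf}

\begin{Pf}[Proof of (\ref{main})]
Let $e:\T\to\C^g$ define a section which is not Zariski dense, and take $p$ from
(\ref{equation}). For $t$ outside a countable union of proper analytic subsets
of $\T$, the Jacobian $J_t$ is simple, $p(\cdot,\tau(t))\not\equiv0$, and $C_t$
is non-hyperelliptic if $g\geq3$. By (\ref{lines}) there is a non-empty
connected open set $U\subset\T$ on which $\tau(t)$ is line-free and $C_t$
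satisfies the hypothesis of (\ref{linear}).

Fix $t\in U$. The cotangent space to $\T$ at $t$ is $H^0(K_{C_t}^2)$, paired
with Beltrami differentials by integration. For $\omega=\sum_j c_j\omega_j$, let
$B(\omega)$ be the covector $c^T\nabla e$ at $t$. This is linear in $\omega$.
Applying (\ref{flat}) to the Teichm\"uller disc of $\omega$, we see that
$B(\omega)$ annihilates $\overline\omega/\omega$. So $B=0$ by (\ref{linear}).

Therefore $\nabla e=0$ on $U$, and $e=a+\tau b$ there for constant
$a,b\in\R^g$. By analytic continuation the same holds on all of $\T$. Now let
$\Lambda$ be the set of $(a',b')\in\R^{2g}$ such that
$p(a'+\tau(t)b',\tau(t))=0$ for all $t$. It is closed and $\Z^{2g}$-invariant.
It is $\Gamma$-invariant because every element of $\Gamma$ is induced by a
mapping class, and it is not all of $\R^{2g}$ by the choice of $p$. By
(\ref{monodromy}) the vector $(a,b)$ is rational, and the section is torsion.
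\end{Pf}


\section{Applications and refinements}

We now derive the remaining statements of the Introduction.

\subsection{Special line bundles}

A torsion relation between an effective divisor and the canonical class produces
a pluricanonical differential with few zeros. We shall use the following
dimension formula, due to Bainbridge, Chen, Gendron, Grushevsky and M\"oller
\cite{BCGGM}.

\begin{Thm}\label{strata}
Consider pairs consisting of a curve of genus $g$ and a non-zero holomorphic
$k$-differential, up to scale, with exactly $n$ distinct zeros of prescribed
orders. A component of this space has dimension $2g-2+n$ if it consists of
$k$-th powers of holomorphic $1$-forms, and dimension $2g-3+n$ otherwise.
\end{Thm}

\begin{Pf}[Proof of (\ref{special})]
By Serre duality we may replace $L$ by $K\otimes L^{-1}$, and so assume that
$0\leq d\leq g-1$. If $d=0$ then $L$ is trivial. Suppose $d\geq1$. The section
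$L^{2g-2}\otimes K^{-d}$ of $J$ maps into the subvariety of $\J$ formed by the
classes $(2g-2)D-dK$ with $D$ effective of degree $d$. The fibres of this
subvariety have dimension at most $d<g$, so by (\ref{main}) the section is
torsion, say of order $\ell$.

Put $k=\ell d$ and $m=\ell(2g-2)$, and consider the analytic space
\[
\mathcal D=\{(t,D):D\in|L_t|\}\subset\Sym^d\V .
\]
For each of its points, $mD$ is the divisor of a $k$-differential on $C_t$ with
at most $d$ distinct zeros. The resulting map from $\mathcal D$ to the union of
the spaces in (\ref{strata}) has discrete fibres, so
\begin{equation}\label{dimD}
\dim\mathcal D\leq2g-2+d\leq3g-3 .
\end{equation}
On the other hand $\mathcal D$ maps onto $\T$, which has dimension $3g-3$. Hence
$d=g-1$ and $m=2k$. Moreover, for almost every $t$ the $k$-differential must be
the $k$-th power of a $1$-form, whose divisor is then $2D$. So $L_t^2\cong K$
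for almost every $t$, and by continuity for every $t$. Finally (\ref{dimD})
forces $h^0(L_t)=1$ for general $t$, so this theta characteristic is odd.
\end{Pf}

Parity is constant in families and $\T$ is simply connected, so the odd theta
characteristics give exactly $2^{g-1}(2^g-1)$ sections of $\Pic^{g-1}(\V/\T)$.
All of them are special. For each, (\ref{dimD}) shows that $h^0(L_t)=1$ for
general $t$, and that
\begin{equation}\label{codim}
\{t:h^0(L_t)\geq3\}\ \text{ has codimension at least two in }\T .
\end{equation}

\subsection{Sections of symmetric products}

We first recall how to produce divisors. Since $\T$ is contractible and Stein,
$H^2(\T,\mathcal O^*)=0$, and so every holomorphic section $L$ of
$\Pic^n(\V/\T)$ is induced by a line bundle $\mathcal L$ on $\V$. The coherent
sheaf $\pi_*\mathcal L$ has rank equal to the general value of $h^0(L_t)$, and
it is globally generated by Cartan's Theorem A. If the rank is positive, take
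the divisor of a non-zero global section and discard the components which do not
dominate $\T$. The result is a meromorphic section of $\Sym^n\V$. Note also that
$\Pic^n(\V/\T)$ has a section for every $n$, because the $(2g-2)$-th roots of
$K^n$ form a finite unramified cover of $\T$.

\begin{Pf}[Proof of (\ref{divisors})]
The construction just described gives meromorphic sections for every $n\geq g$,
by Riemann--Roch, and one for each odd theta characteristic. Conversely, let $Z$
be a meromorphic section of degree $1\leq n\leq g-1$. The restrictions $L_t$ of
$\mathcal O(Z)$ have $h^0>0$ for general $t$, and so for all $t$ by
semicontinuity. They are special by Riemann--Roch. By (\ref{special}), $n=g-1$
and $L$ is an odd theta characteristic. Since $h^0(L_t)=1$ for general $t$, the
divisor $Z$ is determined by $L$.

It remains to decide when this $Z$ is holomorphic. If $g\leq4$, Clifford's
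theorem gives $h^0(L_t)<3$, so $h^0(L_t)=1$ for all $t$. Then $\pi_*\mathcal L$
is a line bundle whose formation commutes with base change, and its local
generators vanish identically on no fibre. So $Z$ is holomorphic.

Let $g\geq5$. On a hyperelliptic curve, twice the $g^1_2$ plus $g-5$ distinct
Weierstrass points is a theta characteristic with $h^0=3$. The mapping class
group permutes the odd characteristics transitively, so the locus (\ref{codim})
is non-empty for each of them. Let $G(t)\in\C^g$ be the gradient at $z=0$ of the
theta function with the odd characteristic corresponding to $L$. By Riemann's
singularity theorem, $G$ vanishes exactly on the locus (\ref{codim}). Elsewhere
the form $\sum_j G_j(t)\omega_j$ has divisor $2D_t$, where $D_t$ is the unique
member of $|L_t|$ \cite[Ch.~IIIb, \S1]{Mum}. If $Z$ were holomorphic, then
$t\mapsto2Z|_{C_t}\in|K_{C_t}|$ would extend $[G]$ to a holomorphic map
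$\T\to\PP^{g-1}$. Locally $G$ would be a holomorphic function times a nowhere
zero vector. Its zero set would then have codimension one, contrary to
(\ref{codim}).
\end{Pf}

The case $n=1$ is Hubbard's theorem. The same reasoning applies to pencils.

\begin{Pf}[Proof of (\ref{applications}), first part]
Let a meromorphic function on $\V$ have degree $d\geq1$ on the general fibre.
Its polar divisor defines a section $L$ of $\Pic^d(\V/\T)$ with $h^0(L_t)\geq2$
for all $t$. If $d\leq g$ then $L$ is special. But the trivial bundle and the
odd theta characteristics have $h^0=1$ at a general point, and the canonical
bundle has degree $2g-2>g$. So $d\geq g+1$ by (\ref{special}). Conversely, if
$\mathcal L$ has degree $g+1$ on the fibres, then $\pi_*\mathcal L$ has rank at
least two. The ratio of two generically independent global sections is
non-constant on the general fibre, and has degree at most $g+1$ there.
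\end{Pf}

\subsection{Siegel space}

Over $\Sieg$, Zariski density refers to the universal abelian variety over
$\Sieg/\Gamma$. Here the flat discs can be written down, and linear algebra
takes the place of (\ref{linear}).

\begin{Lem}\label{siegeldisc}
Let $\tau_0\in\Sieg$ and $Y=\Imag\tau_0$. For $0\neq c\in\C^g$ put
$\eta=Y\overline c$. There is a flat disc passing through $(\tau_0,c)$ at $s=i$
whose tangent vector there is a non-zero multiple of $\eta\eta^T$.
\end{Lem}

\begin{Pf}
In the co-ordinate $w\in\DD$, set
\[
\tau(w)=\tau_0+\frac{2iw}{\eta^T(c-w\overline c)}\;\eta\eta^T .
\]
The denominator does not vanish, since $|\eta^T\overline c|\leq\eta^Tc$. Let
$\omega=(c,\tau_0c)\in\C^{2g}$. A direct calculation gives
$\tau(w)(c-w\overline c)=\tau_0c-w\overline{\tau_0c}$. So the graph of $\tau(w)$
is spanned by $\omega-w\overline\omega$ and by the subspace
$W=\{(c',\tau_0c'):\eta^Tc'=0\}$.

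Consider the Hermitian form $h(x,y)=\Imag(\overline x^{\,T}y)$ on
$\C^g\times\C^g$. It is positive on $W$. The spaces $W$, $\C\omega$ and
$\C\overline\omega$ are mutually orthogonal, and
$h(\omega)=-h(\overline\omega)>0$. Hence $h$ is positive on the graph for
$|w|<1$, which says that $\tau(w)\in\Sieg$. Finally, $\omega-w\overline\omega$
is proportional to $\Real\omega+s\Imag\omega$, so the disc is flat.
\end{Pf}

\begin{Pf}[Proof of (\ref{applications}), second and third parts]
Suppose $e:\Sieg\to\C^g$ defines a section which is not Zariski dense. As in
(\ref{equation}), it is annihilated by a theta polynomial $p\not\equiv0$. By
(\ref{lines}) the line-free points form a non-empty open set. At such a point,
(\ref{flat}) and (\ref{siegeldisc}) give
\[
c^T\,(\nabla e)\big(Y\overline c\;\overline c^{\,T}Y\big)=0
\qquad\text{for all }c\in\C^g .
\]
This is a polynomial identity in $c$ and $\overline c$, so it remains true when
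these are treated as independent variables. Thus $\nabla e$ vanishes on all
symmetric matrices of rank one, and these span the tangent space. It follows
that $e$ has constant Betti co-ordinates, which are rational by
(\ref{monodromy}). This proves the second part.

Now suppose $e:\T\to\C^g$ satisfies $\theta(e,\tau)\equiv0$. By Riemann's
theorem, translation by a suitable theta characteristic identifies the zero set
of $\theta$ in $J_t$ with the effective classes of degree $g-1$. It carries the
odd half-periods to the odd theta characteristics. So $e$ is an odd half-period
by (\ref{special}). If instead $e$ is defined on $\Sieg$, it lies in the
universal theta divisor, and so has constant Betti co-ordinates by the second
part. Composing with the period map $\T\to\Sieg$ shows that these are the
co-ordinates of an odd half-period.
\end{Pf}


\end{document}
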